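\documentclass[a4paper]{article}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\G}{\mathcal G}
\newcommand{\W}{\mathcal W}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\entw}{\operatorname{entw}}
\newcommand{\Val}{\operatorname{Val}}
\newcommand{\Ex}{\mathbb E}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\title{An unconditional dichotomy for succinct enumeration\\ of conjunctive queries with projections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bagan, Durand and Grandjean showed that an acyclic conjunctive query without self-joins can be enumerated with constant delay after linear preprocessing if and only if it is free-connex, provided that Boolean matrices cannot be multiplied in quadratic time. We prove this dichotomy without any hypothesis for algorithms that, like theirs, use a constant number of writable words while enumerating. The lower bound holds for every data structure of almost linear size, however it is computed. In particular, it applies to listing the non-zero entries of a sparse Boolean matrix product.

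More generally, we classify all self-join-free queries: whenever some format of almost linear size allows such enumeration, a deterministic d-representation of linear size does too. The proof combines an entropy argument in the cell-probe model with instances built from algebraic geometry codes. We also determine how large d-representations of homomorphisms have to be. For every left-hand-side structure the worst-case exponent is exactly its entropic width.
\end{abstract}

\section{Introduction}

The answers to a conjunctive query $\varphi$ on a database $\B$ are projections of the homomorphisms from the query structure $\A$ to $\B$. There can be far more answers than tuples in $\B$, so one would like to store them implicitly and produce them one at a time. A standard way to do this is the \emph{d-representation} of Olteanu and Z\'avodn\'y \cite{OZ}, a circuit of unions and Cartesian products. Berkholz and Vinall-Smeeth \cite{BV} proved that, for bounded arity, $\Hom(\A,\B)$ has d-representations of polynomial size exactly when $\A$ has bounded treewidth. They asked how to close the gap between their upper and lower bounds, and whether another format could be more succinct and still allow efficient enumeration.

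For linear size, the second question leads to the basic theorem of query enumeration. Bagan, Durand and Grandjean \cite{BDG} showed that \emph{free-connex} acyclic queries can be enumerated with constant delay after linear preprocessing. For all other acyclic queries without self-joins they ruled this out, assuming that Boolean matrices cannot be multiplied in quadratic time. Their algorithm, like many later ones, has \emph{constant memory}: while enumerating, it only reads the precomputed structure and writes to a constant number of registers. This is a standard regime for enumeration, see \cite{Seg,CS}.

In this work we show that in this regime no hypothesis is needed. We place no restriction on the format of the data structure or on the time spent building it. Call a query \emph{weakly free-connex} if its free variables induce an acyclic hypergraph and the free neighbours of each connected set of quantified variables lie in a single atom. Our main result is the following.

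\begin{theorem}\label{thm:main}
Let $\varphi$ be a self-join-free conjunctive query with at least one free variable. Then the following are equivalent:
\begin{enumerate}
\item $\varphi$ is weakly free-connex.
\item For every $\B$, the answer set $\varphi(\B)$ has a deterministic d-representation of constant depth and size $O(\|\B\|)$.
\item Some algorithm enumerates $\varphi(\B)$ with constant delay and constant memory from a read-only data structure of size $\|\B\|^{1+o(1)}$, which may depend on $\B$ in an arbitrary way.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:bdg}
An acyclic self-join-free conjunctive query can be enumerated with linear preprocessing, constant delay and constant memory if and only if it is free-connex.
\end{corollary}

The lower bound also holds for amortised delay, for randomised algorithms, and for algorithms that repeat answers or omit half of them (Theorem~\ref{thm:lower}). It rules out constant-time sampling and random access with no restriction on memory (Corollary~\ref{cor:sample}). It does not cover enumeration algorithms that keep an unbounded amount of writable memory between outputs.

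The central case is the Boolean matrix product $\exists y\,(R(x,y)\wedge S(y,z))$. Here the join of $R$ and $S$ is easy to enumerate, and the answers even have a non-deterministic d-representation of linear size. If every answer has few witnesses $y$, then running through the join lists the answers at constant amortised cost, with repetitions. So hard instances need very uneven numbers of witnesses. We construct databases in which almost all tuples of the join collapse onto few answers. The remaining tuples give almost all the answers, and they are the edges of a random induced subgraph of a graph without 4-cycles. We then prove that no small data structure can list such edges.

Our second result answers the first question of \cite{BV}. Let $\mathsf d_\A(N)$ be the maximum, over all $\B$ with $\|\B\|\le N$, of the size of a smallest d-representation of $\Hom(\A,\B)$. Let $\entw(\A)$ be the entropic width of Abo Khamis, Ngo and Suciu \cite{ANS}, whose definition we recall in Section~\ref{s:exact}.

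\begin{theorem}\label{thm:entw}
For every structure $\A$, of any arity and possibly with self-joins,
\[
\mathsf d_\A(N)=O\big(N^{\entw(\A)}\big)\qquad\text{and}\qquad \mathsf d_\A(N)\ge N^{\entw(\A)-o(1)}.
\]
\end{theorem}

\subparagraph*{Related work}
Brault-Baron \cite{BB} extended the dichotomy of \cite{BDG} to cyclic queries under a hypothesis on hypercliques. The lower bounds in this line of work are conditional, see the survey \cite{Men}, and so are the space bounds for set intersection and triangle problems in \cite{GKLP}. If writable memory is unrestricted, an unconditional bound is regarded as out of reach of current techniques \cite{BC}. Self-joins can make queries easier \cite{CS}, which is why Theorem~\ref{thm:main} excludes them.

Our cell-probe argument borrows several ideas. We cut a run into blocks as Borodin and Cook do \cite{BoC}, and we reveal a random part of the data structure as in cell sampling \cite{Sie,PTW}. Grouping cells that are often read together resembles the sunflower arguments for relaxed local decoding \cite{GL}. The conditional copy in Claim~\ref{cl:source} is the device of Zhang and Yeung \cite{ZY}. Cell sampling alone does not suffice, for a reason explained in Section~\ref{s:edges}. The graph in Section~\ref{ss:graph} is a function-field analogue of the point--line graphs that Goh and Hatami \cite{GH} built from number fields to obtain constant-cost communication protocols, following the integer construction in \cite{CLV}.

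The best previous lower bounds on $\mathsf d_\A$ are those of Berkholz and Vinall-Smeeth \cite{BV2}: $N^{\Omega(\operatorname{tw})}$ for bounded arity and $N^{\Omega(\operatorname{subw}^{1/4})}$ in general, in terms of treewidth and submodular width. The upper bound in Theorem~\ref{thm:entw} is essentially an argument from \cite{ANS}. Fan, Koutris and Zhao \cite{FKZ} showed that entropic width governs semiring circuits whose inputs are whole tuples, by reading a tree decomposition off each parse tree. Their bound does not carry over to the more general d-representations \cite{BV2}. We combine their idea with the use of random graphs without large bicliques in \cite{BV}. Lanzinger, Merkl and Suciu \cite{LMS} found a graph with $\entw<\operatorname{subw}$, so by Theorem~\ref{thm:entw} submodular width is not the exact exponent.

\section{Preliminaries}

We write $[n]=\{1,\dots,n\}$, and logarithms have base 2. A graph is \emph{$C_4$-free} if any two distinct vertices have at most one common neighbour.

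\subparagraph*{Structures and queries}
All structures are finite and relational, and each element occurs in some tuple. The size $\|\B\|$ is the number of tuples, and the elements of a database $\B$ are numbered $1,\dots,|B|$. A \emph{conjunctive query} $\varphi=(\A,F)$ is a structure $\A$ with a set $F\subseteq A$ of free variables. Its answer set is $\varphi(\B)=\{h|_F : h\in\Hom(\A,\B)\}$. It is \emph{self-join-free} if every relation of $\A$ has exactly one tuple. The query is fixed throughout, so constants may depend on it.

An \emph{edge} of $\A$ is the set of elements of one of its tuples. Two distinct elements are adjacent in the \emph{Gaifman graph} if they lie in a common edge. Tree decompositions of $\A$ are those of its Gaifman graph. Every edge is contained in a bag of each of them.

\subparagraph*{Acyclicity}
A set $U\subseteq A$ is \emph{acyclic} if the Gaifman graph on $U$ is chordal and each of its cliques is contained in an edge. Equivalently, the sets $e\cap U$, for edges $e$, have a join tree \cite{BFMY}. The query is acyclic if $A$ is. A \emph{component} is a connected component $K$ of the Gaifman graph on $A\setminus F$, and $\partial K$ is the set of free variables adjacent to $K$.

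\begin{definition}
A query is \emph{weakly free-connex} if $F$ is acyclic and, for each component $K$, the set $\partial K$ is contained in an edge.
\end{definition}

An acyclic query is free-connex if and only if no induced path with at least three vertices has free ends and quantified inner vertices \cite{BDG}. This says that every $\partial K$ is a clique. Subsets of acyclic sets are acyclic, so for acyclic queries the two notions agree.

\subparagraph*{Entropy}
We write $H$ for Shannon entropy and $I$ for mutual information. Besides the chain rule we use two standard facts. If $\xi'$ is an independent copy of $\xi$, then $H(\xi)\ge-\log\Pr[\xi=\xi']$. A random set of $b$-bit strings of expected size $m$ has entropy at most $m(b+1)+1$.

\section{Representations and enumerators}

\subparagraph*{d-representations}
A \emph{d-representation} $C$ is a circuit in which each gate $g$ computes a set $S_g$ of maps with a common non-empty domain $\dom(g)$. An input gate computes a single map $\{a\mapsto b\}$. A $\cup$-gate takes the union of children with equal domains, and a $\times$-gate takes the product of children with disjoint domains. The circuit represents the set computed by its sink, and the empty circuit represents $\emptyset$. It is \emph{deterministic} if all unions are disjoint. Its size $\|C\|$ is the number of gates and wires. A \emph{proof tree} starts at the sink and keeps one child of each $\cup$-gate and all children of each $\times$-gate that it reaches. Its inputs form a represented map, and every represented map arises in this way.

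We use one result of \cite{OZ}: the join of relations whose scopes have a join tree has a deterministic d-representation of linear size, whose depth depends only on the scopes.

\begin{proof}[Proof of Theorem~\ref{thm:main}, $(1)\Rightarrow(2)\Rightarrow(3)$]
For each edge $e$ let $T_e$ be the projection of $\varphi(\B)$ to $e\cap F$, so that $|T_e|\le\|\B\|$. We claim that $\varphi(\B)$ is the join of the $T_e$. It is clearly contained in this join.

Conversely, let $f$ belong to the join. Each $\partial K$ lies in an edge, so some homomorphism $h_K$ agrees with $f$ on $\partial K$. Extend $f$ by $h_K$ on each component $K$. Every edge is contained in $F$ or in some $K\cup\partial K$, so the extension is a homomorphism. This proves the claim, and as $F$ is acyclic, (2) follows.

In a deterministic d-representation the proof trees correspond bijectively to the represented maps. If the depth is constant, they have constant size. Running through them in lexicographic order takes constant time per tree and one pointer per gate of the current tree. This gives (3).
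\end{proof}

\subparagraph*{Enumerators}
For the converse we use a model in which computation is free.

\begin{definition}
An \emph{enumerator} with $S$ cells of $w$ bits and memory $M$ has at most $2^M$ states, one of them initial, and a decision tree for each state. An inner node of a tree \emph{probes} an address in $[S]$ and branches on the $w$-bit content of that cell. A leaf either halts, or specifies an output (possibly blank) and the next state.
\end{definition}

A \emph{data structure} assigns a content to each cell, and this determines a run from the initial state. A \emph{step} is the evaluation of one tree. The \emph{cost} is the number of steps plus the number of probes. Note that only the memory carried from one step to the next is limited.

A RAM with $O(\log N)$-bit words and constant memory is an enumerator with $M=O(\log N)$, whose state is the content of its registers after an output. If it scatters its structure over a polynomially large address space, perfect hashing \cite{FKS} stores the written cells in linear space at a cost of $O(1)$ probes per access.

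We say that an enumerator \emph{$c$-lists} $\varphi$ on $\B$, for a size bound $N\ge\|\B\|$, if on some data structure its run costs at most $c(|\varphi(\B)|+N)$, all non-blank outputs are answers, and at least half of the answers are output. The implication $(3)\Rightarrow(1)$ is contained in the next theorem, which we prove in Section~\ref{s:dich}.

\begin{theorem}\label{thm:lower}
Let $\varphi$ be self-join-free and not weakly free-connex. For every $c$ there are $\gamma>0$ and arbitrarily large $N$ such that no enumerator with $S\le N^{1+\gamma}$ and $w,M\le c\log N$ $c$-lists $\varphi$ on all $\B$ with $\|\B\|\le N$. This remains true if the enumerator is chosen at random and only has to succeed with probability $1/2$ for each $\B$.
\end{theorem}

\begin{corollary}\label{cor:sample}
For such $\varphi$, no read-only data structure of $\|\B\|^{1+o(1)}$ words allows one to return a uniformly random answer, or the $i$-th answer in some order, with $O(1)$ expected probes.
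\end{corollary}

\begin{proof}
Store $T=|\varphi(\B)|$ in the structure and use a counter as the state. Either draw $4T$ independent samples or request all $T$ indices. Hard-wiring the coin tosses gives a random enumerator. Each answer is missed with probability at most $e^{-4}$. By Markov's inequality, with probability at least $1/2$ the cost is $O(T+1)$ and half of the answers are output.
\end{proof}

\section{A lower bound for induced edges}\label{s:edges}

Let $\G$ be a $d^2$-regular $C_4$-free graph with vertex set $V$, where $|V|\le d^c$ for a constant $c$. Put $n=|V|/d$, and note that $n\ge d$. Let $X\subseteq V$ contain each vertex independently with probability $1/d$.

Call $X$ \emph{typical} if $|X|\le2n$, every vertex has at most $2d$ neighbours in $X$, and $\G[X]$ has at least $nd/4$ edges. This holds with probability $1-o(1)$ as $d\to\infty$. The first two conditions follow from the Chernoff bound. The third follows from Chebyshev's inequality, as the number of edges has mean $nd/2$ and variance at most $nd/2+nd^2$.

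\begin{theorem}\label{thm:edges}
For every integer $c\ge2$ there is an $\varepsilon>0$ such that the following holds for all sufficiently large $d$ and all $\G$ as above. Fix an enumerator with $S\le nd^\varepsilon$ and $w,M\le c\log d$. Call $X$ \emph{easy} if on some data structure the run costs at most $cnd$, all non-blank outputs are edges of $\G[X]$, and at least $nd/c$ distinct edges are output. Then $X$ is easy with probability less than $1/c$.
\end{theorem}

The usual cell-sampling argument would show that a few cells reveal too many elements of $X$. This fails here. The structure may keep each vertex in its own cell and read that cell whenever it outputs the vertex. We instead look at the moment when the enumerator first addresses a cell tied to the second end of an edge. At that moment it has already found a neighbour of the first end that lies in $X$, which is an unlikely event. We show that each such event costs about $\frac12\log d$ bits of the state from which the enumerator started. After constantly many edges the state is used up.

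For the rest of this section put
\[
\ell=\log d,\quad L=4c+2,\quad t=8c^2L^2,\quad k=t+2L,\quad \varepsilon=\frac{(4k^2)^{-k^2}}{8k^3}.
\]
Asymptotic notation refers to $d\to\infty$, with constants depending only on $c$. Suppose for a contradiction that $X$ is easy with probability at least $1/c$. For each easy typical $X$ fix a data structure witnessing that it is easy.

\subsection{Windows and clusters}

Fix such an $X$. Cut the run into segments, ending a segment whenever $2L^2$ further edges have been output for the first time. There are at least $nd/(4cL^2)$ complete segments, and at most $nd/(8cL^2)$ of them cost more than $t$. Call the complete segments of cost at most $t$ \emph{windows}.

Among the $2L^2$ new edges of a window, some $L$ form a star or a matching. Fix $L$ such edges and call them \emph{chosen}. No edge is chosen in two windows. Hence there are $\Theta(nd)$ windows, and each vertex is an end of a chosen edge in at most $2d$ of them.

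A cell is \emph{heavy} if more than $d^{1+\varepsilon}$ windows probe it, and \emph{light} otherwise. Let $\Gamma_0$ be the set of address--content pairs of the heavy cells. Each window makes at most $t$ probes, so $|\Gamma_0|=O(nd^{-\varepsilon})$.

We describe a window by a sequence $z_1,z_2,\dots$ of at most $k$ \emph{items}:
\begin{enumerate}
\item first an end of a chosen edge, which is the centre if these edges form a star;
\item then, for each probe of a light cell in turn, its address and content;
\item finally the remaining ends of the chosen edges, each once.
\end{enumerate}
The \emph{name} of an item is its address if it is a cell, and the item itself if it is a vertex. The \emph{header} $s$ of the window consists of $z_1$ and the state in which the window starts.

The \emph{type} of the window records the number of items of each kind and the pairs of positions that form chosen edges. For each item of the third kind it also records a step of the window that outputs it, and which end of that output it is. There are $O(1)$ types. Windows of a fixed type have two properties.
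\begin{itemize}
\item[(W1)] The name of $z_j$ is determined by $s$, $\Gamma_0$ and $z_1,\dots,z_{j-1}$, by a rule that does not depend on $X$. Indeed, we can simulate the enumerator from the state in $s$.
\item[(W2)] At each position at most $nd^\varepsilon$ different items occur, and each name occurs in at most $d^{1+\varepsilon}$ windows.
\end{itemize}

We now group together the positions whose items almost determine each other. For a set of positions, the \emph{record} of a window is its tuple of items at these positions.

\begin{lemma}\label{lem:clusters}
There are a family $\mathfrak X$ of easy typical sets with $\Pr[X\in\mathfrak X]=\Omega(1)$, a type, a number $\eta\in[\varepsilon,1/(8k^3)]$ and a partition of the positions into \emph{clusters} with the following property. Every $X\in\mathfrak X$ has a set $\W=\W(X)$ of $\Theta(nd)$ windows of this type such that:
\begin{enumerate}
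\item[(a)] the record of each cluster takes at most $nd^{(2k-1)\eta}$ values on $\W$;
\item[(b)] for two positions in different clusters, any given pair of items occurs there in at most $d^{1-4k^2\eta}$ windows of $\W$;
\item[(c)] the two ends of each chosen edge lie in different clusters.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix an easy typical $X$ and let $\W_0$ be the set of windows of its most frequent type. For $W\in\W_0$ and positions $j\ne j'$, let $\mu_{jj'}(W)$ be the number of windows in $\W_0$ that agree with $W$ at both positions. Put $\eta_u=(4k^2)^u\varepsilon$.

There are fewer than $k^2$ pairs of positions. So for some $u\in\{0,\dots,k^2-1\}$ no $\mu_{jj'}(W)$ lies in the interval $(d^{1-\eta_{u+1}},d^{1-\eta_u}]$. Call $j$ and $j'$ \emph{close} in $W$ if $\mu_{jj'}(W)>d^{1-\eta_u}$. A constant fraction of $\W_0$ shares the same $u$ and the same close pairs. Let $\W$ be this set, let $\eta=\eta_u$, and let the clusters be the connected components of the graph of close pairs. Then (b) holds.

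If $j$ and $j'$ are close, then by (W2) each item at $j$ occurs in $\W$ with at most $d^{1+\varepsilon}/d^{1-\eta}\le d^{2\eta}$ different items at $j'$. Following a spanning tree of a cluster, its record takes at most $nd^{\varepsilon}d^{2\eta(k-1)}$ values. This gives (a).

A chosen edge determines its window. If both its ends were in one cluster, (a) would give $|\W|\le nd^{(2k-1)\eta}=o(nd)$. This proves (c).

Finally, there are $O(1)$ possibilities for the type, for $u$ and for the close pairs. Let $\mathfrak X$ consist of the sets $X$ that lead to the most likely one.
\end{proof}

Number the clusters $1,\dots,r$ in the order of their first positions, and write $Z_i$ for the record of cluster $i$. For each chosen edge, call the end in the later cluster its \emph{target} and the other end its \emph{source}. The $L$ targets are distinct. This is clear for a matching, and the centre of a star lies in cluster 1 and so is never a target. Thus, if cluster $i$ contains $g_i$ targets, then $\sum_ig_i=L$.

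\subsection{The entropy argument}

From now on $X$ is conditioned to lie in $\mathfrak X$, and $W$ is uniform in $\W(X)$. The header, items and records are those of $W$. Let $Q=\lceil d^{2k\eta}\rceil$, so that $Q^k\le d^{3k^2\eta}$. Independently of $X$ and $W$, choose $h=(h_1,\dots,h_r)$, where the $h_i$ are independent uniformly random functions from the set of all possible records to $[Q]$.

For $i\ge1$, let $\Gamma_i$ be the set of values that the record of cluster $i$ takes on $\W(X)$ and that have the same image under $h_i$ as $Z_i$. Thus $\Gamma_i$ hides $Z_i$ in a small random sample. Put $R_i=(h,\Gamma_0,\dots,\Gamma_i)$. By Lemma~\ref{lem:clusters}(a), and since a record has $O(\ell)$ bits,
\begin{equation}\label{eq:small}
\Ex|\Gamma_i|\le 2nd^{-\varepsilon}\quad(i\ge1),\qquad I(X;R_i)\le H(\Gamma_0,\dots,\Gamma_i)=O(nd^{-\varepsilon}\ell).
\end{equation}

Fix a cluster $i$. Write $R=R_{i-1}$, $g=g_i$ and $y=(h_1(Z_1),\dots,h_{i-1}(Z_{i-1}))$. Note that $R$ is a function of $(X,h,y)$. Let $\kappa$ be the name of the first item of the cluster. Let $\tau=(\tau_1,\dots,\tau_g)$ be its targets and $\rho=(\rho_1,\dots,\rho_g)$ the corresponding sources.

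The first claim says that the earlier samples reveal little about which part of $X$ the window visits next.

\begin{claim}\label{cl:fresh}
We have $H(\kappa\mid X,R)\ge\log n-4k^2\eta\ell-O(1)$. Moreover, $H(\tau_a\mid X,R)\ge\log n-O(1)$ for each $a\in[g]$.
\end{claim}

\begin{proof}
By (W2), $H(\kappa\mid X,h)\ge\log(|\W|/d^{1+\varepsilon})$. Conditioning on $y$ loses at most $k\log Q\le 3k^2\eta\ell$. This gives the first bound.

For the second we use the calculation behind the leftover hash lemma. Fix $X$, and let $W'$ be an independent uniform window, with corresponding $\tau'$, $Z'_j$ and $y'$. We have $\tau_a=\tau'_a$ with probability at most $2d/|\W|$. If $Z_j\ne Z'_j$ for all $j<i$, then $y=y'$ with probability $Q^{-(i-1)}$ over $h$. For each $j<i$, Lemma~\ref{lem:clusters}(b) bounds the probability that both $\tau_a=\tau_a'$ and $Z_j=Z_j'$ by $dQ^{-k}/|\W|$. Hence
\[
\Pr[(\tau_a,y)=(\tau_a',y')]\le\frac{(k+2)\,d}{Q^{i-1}|\W|}=O\Big(\frac1{nQ^{i-1}}\Big).
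\]
By Jensen's inequality over $h$, we get $H(\tau_a,y\mid X,h)\ge\log n+(i-1)\log Q-O(1)$. Now subtract $H(y\mid X,h)\le(i-1)\log Q$.
\end{proof}

Without knowledge of $X$, each target is harder to predict by a further $\ell$ bits. Otherwise $R$ would compress $X$.

\begin{claim}\label{cl:target}
If $g\ge1$, then $H(\tau\mid R)\ge\log n+g\ell-o(\ell)$.
\end{claim}

\begin{proof}
Let $m=\lceil nd^{-\varepsilon/2}\rceil$. Given $(X,R)$, draw $\tau^1,\dots,\tau^m$ independently from the conditional distribution of $\tau$. Let $Y\subseteq X$ be the set of vertices occurring in them.

We first show that there are few repetitions. Let $Y'$ be the set of vertices in $\tau^1,\dots,\tau^{b-1}$, and let $\pi=\Pr[\tau^b_a\in Y']$. As $\tau^b$ is independent of $Y'$ given $(X,R)$, and $|X|\le 2n$,
\[
H(\tau_a\mid X,R)=H(\tau^b_a\mid X,R,Y')\le1+\pi\log(gm)+(1-\pi)\log(2n).
\]
By Claim~\ref{cl:fresh}, $\pi\log(2n/(gm))=O(1)$, so $\pi=O(1/\ell)$. The entries of each $\tau^b$ are distinct, and therefore $\Ex|Y|\ge(1-o(1))gm$.

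Given any value of $(R,\tau^1,\dots,\tau^m)$, the conditional distribution of $X$ is supported on the supersets of $Y$. These have prior probability $O(d^{-|Y|})$, since $\Pr[\mathfrak X]=\Omega(1)$. A distribution supported on an event of prior probability $p$ has relative entropy at least $\log(1/p)$ with respect to the prior. Hence
\[
I(X;R,\tau^1,\dots,\tau^m)\ge\ell\,\Ex|Y|-O(1)\ge(1-o(1))gm\ell .
\]
On the other hand, by \eqref{eq:small} and conditional independence,
\[
I(X;R,\tau^1,\dots,\tau^m)\le O(nd^{-\varepsilon}\ell)+m\big(H(\tau\mid R)-H(\tau\mid X,R)\big).
\]
Divide by $m$ and use $H(\tau\mid X,R)\ge\log n-O(1)$.
\end{proof}

Since $\G$ is $C_4$-free, the sources carry half of the information in the targets.

\begin{claim}\label{cl:source}
If $g\ge1$, then $I(\rho;\tau\mid\kappa,R)\ge\frac12H(\tau\mid\kappa,R)-o(\ell)$.
\end{claim}

\begin{proof}
Let $\rho'$ be a copy of $\rho$ that is conditionally independent of it given $U=(\tau,\kappa,R)$. Then
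\[
I(\rho,\rho';\tau\mid\kappa,R)\le2H(\rho\mid\kappa,R)-2H(\rho\mid U)=2I(\rho;\tau\mid\kappa,R).
\]
So it suffices to show that $H(\tau\mid\rho,\rho',\kappa,R)=o(\ell)$. If $\rho_a\ne\rho'_a$, then $\tau_a$ is their unique common neighbour. As $\tau$ has $O(\ell)$ bits, it remains to show that $\Pr[\rho_a=\rho'_a]=o(1)$ for each $a$.

By convexity, the expected collision probability of $\rho_a$ can only increase if we condition on $(X,h,y,Z_i)$, which determines $U$. For fixed $X$ and $h$, the values of $(y,Z_i)$ split $\W$ into at most $Q^knd^{2k\eta}$ classes, and $W$ is uniform on its class. Within a class $\tau_a$ is constant. The edge $\{\rho_a,\tau_a\}$ determines the window, so $\rho_a$ is injective on the class. The expected collision probability is therefore the number of classes divided by $|\W|$. This is $O(d^{5k^2\eta-1})=o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:edges}]
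Let $\sigma_i=(s,Z_1,\dots,Z_i)$ and $\Phi_i=H(\sigma_i\mid R_i)$. Then
\[
\Phi_0\le M+\log|V|\le2c\ell .
\]
Consider cluster $i$, with the notation above. Every position before its first one belongs to an earlier cluster. So by (W1), $\kappa$ is a function of $\sigma_{i-1}$ and $R$. The sources $\rho$ are part of $\sigma_{i-1}$, while $\kappa$ and $\tau$ are functions of $Z_i$. If $g\ge1$, the three claims give
\begin{align*}
I(\sigma_{i-1};Z_i\mid R)&\ge H(\kappa\mid R)+I(\rho;\tau\mid\kappa,R)\\
&\ge\tfrac12H(\kappa\mid R)+\tfrac12H(\kappa,\tau\mid R)-o(\ell)\\
&\ge\log n+\tfrac12g\ell-4k^2\eta\ell-o(\ell).
\end{align*}
If $g=0$, the same bound follows from $I(\sigma_{i-1};Z_i\mid R)\ge H(\kappa\mid R)$ and Claim~\ref{cl:fresh}.

Since $Z_i\in\Gamma_i$, \eqref{eq:small} gives $H(Z_i\mid R_i)\le\log\Ex|\Gamma_i|\le\log n$. Thus
\begin{align*}
\Phi_i&\le H(Z_i\mid R_i)+H(\sigma_{i-1}\mid Z_i,R_{i-1})\\
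&\le\log n+\Phi_{i-1}-I(\sigma_{i-1};Z_i\mid R_{i-1})\\
&\le\Phi_{i-1}-\tfrac12g_i\ell+4k^2\eta\ell+o(\ell).
\end{align*}
Summing over the at most $k$ clusters and using $\eta\le1/(8k^3)$, we obtain
\[
0\le\Phi_r\le2c\ell-\tfrac12L\ell+\tfrac12\ell+o(\ell)=-\tfrac12\ell+o(\ell).
\]
For large $d$ this is a contradiction.
\end{proof}

\section{The enumeration dichotomy}\label{s:dich}

We now encode induced edges as query answers. We first construct a suitable graph, then use it to build hard instances for two basic patterns, and finally find one of these patterns in every query that is not weakly free-connex.

\subsection{An incidence graph with a gap}\label{ss:graph}

Let $q=256$, and write $*$ for the coordinatewise product of vectors.

\begin{lemma}\label{lem:codes}
For infinitely many $\lambda$ there are linear codes $C_1\subseteq C_2\subseteq\mathbb F_q^\lambda$ such that $\dim C_1\ge\lambda/10$, $a*x\in C_2$ for all $a,x\in C_1$, and every non-zero word of $C_2$ has more than $\lambda/2$ non-zero entries.
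\end{lemma}

\begin{proof}
Garcia and Stichtenoth \cite{GS} give function fields over $\mathbb F_{256}$ of unbounded genus in which the ratio of the number of rational places to the genus tends to 15. So for infinitely many $\lambda$ there is one with $\lambda+1$ rational places and genus at most $\lambda/10$.

Let $P$ be one of these places and $m=\lfloor\lambda/5\rfloor$. For $j=1,2$, obtain $C_j$ by evaluating the Riemann--Roch space $\mathcal L(jmP)$ at the other $\lambda$ places. Products of functions in $\mathcal L(mP)$ lie in $\mathcal L(2mP)$. A non-zero function in $\mathcal L(2mP)$ has at most $2m<\lambda/2$ zeros. In particular evaluation is injective, and Riemann's theorem gives $\dim C_1\ge m+1-\lambda/10\ge\lambda/10$.
\end{proof}

Let $\mathcal P$ be the bipartite graph with \emph{points} $(x,x')\in C_1\times C_2$ and \emph{lines} $(a,a')\in C_1\times C_2$, in which a point and a line are \emph{incident} if $x'=a*x+a'$. Put $d=\sqrt{|C_1|}$ and $\nu=|C_1||C_2|$. Then $\mathcal P$ is $d^2$-regular, it has $\nu$ vertices on each side, $d=2^{\Theta(\lambda)}$, and $d^4\le\nu\le q^{2\lambda}$.

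The graph is $C_4$-free. Suppose that two distinct points lie on two distinct lines. Then their first components $x_1,x_2$ and $a_1,a_2$ satisfy $x_1\ne x_2$, $a_1\ne a_2$ and $(a_1-a_2)*(x_1-x_2)=0$. This is impossible, as both factors have more than $\lambda/2$ non-zero entries.

The property we need for projections is that a non-incident pair violates the equation $x'=a*x+a'$ in more than half of the coordinates. We restate this in terms of sets. Let
\[
J=\{(i,\xi,\xi',\alpha,\alpha')\in[\lambda]\times\mathbb F_q^4:\ \xi'\ne\alpha\xi+\alpha'\}.
\]
For a point $u=(x,x')$, let $J_u$ consist of the elements of $J$ with $(\xi,\xi')=(x_i,x'_i)$. For a line $v=(a,a')$, let $J_v$ consist of those with $(\alpha,\alpha')=(a_i,a_i')$. All these sets have size $\lambda(q^2-q)$, and $|J_u\cap J_v|$ is the number of violated coordinates. With $\theta=2\lambda(q^2-q)$ we get
\begin{equation}\label{eq:gap}
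|J_u\cup J_v|=\theta\ \text{ if $u,v$ are incident},\qquad |J_u\cup J_v|<\theta-\lambda/2\ \text{ otherwise}.
\end{equation}

\subsection{Two hard patterns}

A \emph{pattern} is a family of subsets of $[k]$, called \emph{scopes}, together with a set of output coordinates. An \emph{instance} gives a relation $T_f$ for each scope $f$. Its \emph{result} is the projection of the join of these relations to the output coordinates.

The \emph{product pattern} has scopes $\{1,2\}$ and $\{2,3\}$ and outputs $1$ and $3$. For $k\ge3$, the \emph{$k$-simplex pattern} has all $(k-1)$-subsets of $[k]$ as scopes and outputs every coordinate.

\begin{lemma}\label{lem:hard}
Fix one of these patterns. For arbitrarily large $d$ there are a $d^2$-regular $C_4$-free graph $\G$ with $nd=d^{O(1)}$ vertices, a set $\Omega$ of $d^{O(1)}$ values, and a partial map $\psi$ from tuples over $\Omega$ to edges of $\G$, with the following property. For each typical $X$ there is an instance over $\Omega$ with $O(n)$ tuples whose result consists of
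\begin{enumerate}
\item a set that $\psi$ maps bijectively onto the edges of $\G[X]$, and
\item $o(nd)$ further tuples, on which $\psi$ is undefined.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{The product pattern.} Let $\Sigma$ be an alphabet of constant size $2^{4q^4}$. Choose a maximal set $\Lambda\subseteq\Sigma^J$ in which any two distinct words agree in fewer than $\theta$ positions. Each word agrees in at least $\theta$ positions with at most $2^{|J|}|\Sigma|^{|J|-\theta}$ words. So
\[
|\Sigma|^{\theta}\,2^{-|J|}\le|\Lambda|\le|\Sigma|^{|J|}=d^{O(1)}.
\]
Let $\G$ be the disjoint union of $|\Lambda|$ copies of $\mathcal P$, with vertices $(b,u)$ for $b\in\Lambda$ and $u\in V(\mathcal P)$. Define
\begin{align*}
T_{\{1,2\}}&=\big\{\big((u,b|_{J_u}),\,b\big):(b,u)\in X,\ u\text{ a point}\big\},\\
T_{\{2,3\}}&=\big\{\big(b,\,(v,b|_{J_v})\big):(b,v)\in X,\ v\text{ a line}\big\}.
\end{align*}
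These relations have $|X|\le2n$ tuples in total. A tuple of the result has the form $((u,b|_{J_u}),(v,b|_{J_v}))$ with $(b,u),(b,v)\in X$.

If $u$ and $v$ are incident, then by \eqref{eq:gap} the tuple shows $\theta$ positions of $b$, and so determines $b$. Let $\psi$ map it to the edge $\{(b,u),(b,v)\}$. This rule does not depend on $X$, and it gives the bijection in (1).

If $u$ and $v$ are not incident, leave $\psi$ undefined. Such a tuple is determined by $u$, $v$ and a word on $J_u\cup J_v$. By \eqref{eq:gap} there are at most $\nu^2|\Sigma|^{\theta-\lambda/2}$ of them. Since $nd=2\nu|\Lambda|\ge|\Lambda|$ and $|J|\le\lambda q^4$, their number divided by $nd$ is at most
\[
\nu^2\,2^{|J|}\,|\Sigma|^{-\lambda/2}\le2^{32\lambda}\,2^{\lambda q^4}\,2^{-2\lambda q^4}=o(1).
\]

\emph{The $k$-simplex pattern.} Let $\G$ consist of one copy of $\mathcal P$ for each $b\in[\nu]^{k-2}$, so that $n=2\nu^{k-1}/d$. Coordinate 1 holds a point $u$, coordinate $k$ holds a line $v$, and the middle coordinates hold $b$. The relation omitting coordinate $k$ requires $(b,u)\in X$, and the one omitting coordinate 1 requires $(b,v)\in X$. Each other relation requires only that $u$ and $v$ be incident, and so has $d^2\nu^{k-2}\le n$ tuples. The result consists of the tuples $(u,b,v)$ for which $\{(b,u),(b,v)\}$ is an edge of $\G[X]$.
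\end{proof}

\subsection{Reductions from the patterns}

The next reduction is of the kind used for conditional bounds in \cite{BDG,BB}.

\begin{lemma}\label{lem:reduce}
Let $\varphi=(\A,F)$ be self-join-free and not weakly free-connex. For one of the patterns above, every instance with $m$ tuples can be turned into a structure $\B$ with $\|\B\|=O(m)$ whose answers correspond bijectively to the tuples of the result. Each such tuple consists of the values that its answer gives to a fixed list of free variables.
\end{lemma}

\begin{proof}
We find a pattern and disjoint non-empty connected sets $U_1,\dots,U_k\subseteq A$. We will have $U_i\subseteq F$ for output coordinates $i$, and $U_i\cap F=\emptyset$ otherwise. Writing $\chi(e)=\{i:e\cap U_i\ne\emptyset\}$, every $\chi(e)$ will lie in a scope, and every scope will equal $\chi(e)$ for some edge $e$. There are three cases.
\begin{enumerate}
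\item Some clique in $F$ lies in no edge. Take a minimal one, $\{v_1,\dots,v_k\}$. Then $k\ge3$ and each $(k-1)$-subset lies in an edge. Use the $k$-simplex pattern with $U_i=\{v_i\}$.
\item $F$ contains an induced cycle $v_1,\dots,v_j$ with $j\ge4$. Use the 3-simplex pattern with $U_1=\{v_1\}$, $U_2=\{v_2\}$ and $U_3=\{v_3,\dots,v_j\}$. No edge meets all three sets, since the cycle has no triangle.
\item Otherwise $F$ is acyclic, so some $\partial K$ lies in no edge and is therefore not a clique. Take non-adjacent $x,z\in\partial K$. Use the product pattern with $U_1=\{x\}$, $U_2=K$ and $U_3=\{z\}$.
\end{enumerate}

For each edge $e$ choose a scope $f\supseteq\chi(e)$, with equality if $\chi(e)$ is a scope. For every $\bar t\in T_f$, allow on $e$ the assignment that gives the value $t_i$ to the variables in $U_i$ and a fixed dummy value to all other variables. As $\varphi$ is self-join-free, we can prescribe the relations of $\B$ in this way, and $\|\B\|=O(m)$.

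Each $U_i$ is connected, so a homomorphism is constant on it. Since every scope occurs as some $\chi(e)$, these constants form a tuple of the join. Conversely, every tuple of the join defines a homomorphism. Restricting to $F$ keeps exactly the output coordinates.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Apply Lemma~\ref{lem:reduce} to the instances of Lemma~\ref{lem:hard}, and number the elements that occur consecutively. For each typical $X$ we get a structure $\B_X$ with $\|\B_X\|\le N$ and $|\varphi(\B_X)|=\Theta(nd)$. Here $N=\Theta(n)$ does not depend on $X$, and $\log N=\Theta(\log d)$.

Suppose that a random enumerator as in the theorem exists for this $N$. By averaging, some fixed enumerator $c$-lists $\varphi$ on $\B_X$ with probability at least $1/3$ over $X$.

Append to its data structure a table of $O(N)$ cells that translates the elements of $\B_X$ back to their values in $\Omega$. In each step, use $O(1)$ further probes to translate the output, and then apply $\psi$, giving a blank where $\psi$ is undefined. The new enumerator has cost $O(nd)$ and outputs only edges of $\G[X]$. It outputs at least $nd/8-o(nd)$ distinct ones.

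So all conditions of Theorem~\ref{thm:edges}, except possibly the bound on $S$, hold with a constant $c'\ge3$ that depends only on $c$ and $\varphi$. Let $\varepsilon$ be the corresponding constant. As $N\le d^{O(1)}$, we can choose $\gamma>0$ such that $N^{1+\gamma}+O(N)\le nd^\varepsilon$ for large $d$. This contradicts Theorem~\ref{thm:edges}.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}. For Corollary~\ref{cor:bdg}, linear preprocessing writes only linearly many cells, so the query must be weakly free-connex and hence free-connex. The converse is the algorithm of \cite{BDG}.

\section{The exact size of d-representations}\label{s:exact}

For a random map $\xi$ from $A$ to a finite set, write $\xi_U$ for its restriction to $U\subseteq A$. The \emph{entropic width} of $\A$ is
\[
\entw(\A)=\sup_\xi\ \frac{\min_{\mathcal T}\ \max_{U\text{ a bag of }\mathcal T}H(\xi_U)}{\max_{e}H(\xi_e)},
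\]
where $\xi$ ranges over non-deterministic random maps, $\mathcal T$ over tree decompositions and $e$ over edges. Taking independent uniform bits shows that $\entw(\A)\ge(\operatorname{tw}(\A)+1)/r$ in arity $r$. So Theorem~\ref{thm:entw} contains the bounded-arity lower bounds of \cite{BV,BV2}.

\begin{proof}[Proof of Theorem~\ref{thm:entw}, upper bound]
Call a family $\mathcal U\subseteq2^A$ \emph{blocking} if it contains a bag of every tree decomposition. For each blocking family choose a maximal set $M_{\mathcal U}\subseteq\Hom(\A,\B)$ whose members have pairwise distinct restrictions to every $U\in\mathcal U$. A uniform element $\xi$ of $M_{\mathcal U}$ has $H(\xi_U)=\log|M_{\mathcal U}|$ for $U\in\mathcal U$, and $H(\xi_e)\le\log N$ for each edge $e$. Hence $|M_{\mathcal U}|\le N^{\entw(\A)}$.

Let $T_U$ be the set of restrictions to $U$ of the members of all the $M_{\mathcal U}$. For a homomorphism $h$, the family $\mathcal U=\{U:h|_U\notin T_U\}$ is not blocking, since otherwise $h$ could be added to $M_{\mathcal U}$. So some tree decomposition has $h|_U\in T_U$ for all its bags $U$.

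For each tree decomposition, the join of the $T_U$ over its bags consists of homomorphisms, because every edge lies in a bag. This join has a d-representation of size $O(N^{\entw(\A)})$. There are only $O(1)$ possible sets of bags, and we take the union of the resulting circuits.
\end{proof}

For the lower bound we show that the proof trees of any d-representation define tree decompositions, provided that the relations contain no large products. A relation on $e$ is \emph{$a$-thin} if it contains no product $T_1\times T_2$ with $|T_1|,|T_2|\ge a$, where $T_1$ and $T_2$ are relations on the two parts of a partition of $e$.

\begin{lemma}\label{lem:thin}
Let $a\ge2$ and let $C$ be a d-representation of the join of $a$-thin relations $T_e$, one for each edge $e$ of $\A$. Then there are $O(\|C\|)$ pairs $(U,L_U)$, each consisting of a set $U\subseteq A$ and a list $L_U$ of at most $a^{|A|}$ maps on $U$, with the following property. For every represented map $h$ there is a tree decomposition in which each bag $U$ occurs in a pair with $h|_U\in L_U$.
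\end{lemma}

\begin{proof}
At a constant-factor cost in size we may assume that all gates have at most two children. For a gate $g$ and $v\in A$, let $\Val_g(v)$ be the set of values given to $v$ by proof trees that contain $g$. Say that $v$ is \emph{pinned} at $g$ if $|\Val_g(v)|<a$.

Fix a proof tree $\mathcal T$ for $h$. Let the bag of a node $g$ consist of the variables pinned at $g$ or at one of its children in $\mathcal T$. The bag is determined by $g$ and these children, for which there are $O(\|C\|)$ possibilities. For each of them, $h$ has at most $a^{|A|}$ possible restrictions to the bag. It remains to show that the bags form a tree decomposition.

In a proof tree we may replace the subtree below a gate by any other proof tree rooted at that gate. For a child $g'$ of $g$ in $\mathcal T$, this gives three inclusions.
\begin{itemize}
\item If $v\in\dom(g')$, then $\Val_{g'}(v)\subseteq\Val_g(v)$.
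\item If $v\in\dom(g'')$ for a sibling $g''$ of $g'$ in $\mathcal T$, then $\Val_{g''}(v)\subseteq\Val_{g'}(v)$.
\item If $v\notin\dom(g)$, then $\Val_g(v)\subseteq\Val_{g'}(v)$.
\end{itemize}
So $\Val(v)$ grows along every path that starts at the leaf of $v$, if we skip the node at which the path turns from going up to going down. At its own leaf $v$ is pinned. If $v$ is pinned at $g$, it is thus pinned along the whole path from its leaf to $g$, except possibly at the turning node. That node has a child at which $v$ is pinned. Hence the nodes whose bags contain $v$ form a non-empty connected set.

Now let $u\ne v$ lie in a common edge $e$. Consider the path between their leaves, and skip its turning node. Every remaining node $g$ has exactly one of $u,v$ in its domain. By the replacement property, the restrictions to $e$ of the proof trees through $g$ form a product across $e\cap\dom(g)$ and $e\setminus\dom(g)$. This product lies in $T_e$, so $u$ or $v$ is pinned at $g$.

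The path starts with $u$ pinned and ends with $v$ pinned. So it has two consecutive nodes with $u$ pinned at the first and $v$ at the second. They are parent and child, or siblings. In both cases some bag contains $u$ and $v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:entw}, lower bound]
Let $\delta>0$. By continuity there is a $\xi$ with rational probabilities for which the numerator $\beta$ and the denominator $\alpha$ in the definition of $\entw$ satisfy $\beta/\alpha>\entw(\A)-\delta$.

Let $m$ be a large multiple of the common denominator of these probabilities. Let $Z$ be the set of sequences of $m$ maps whose empirical distribution is exactly that of $\xi$. We view such a sequence as a map from $A$ to $m$-tuples of values. Permutations of the $m$ positions act transitively on $Z$. So for each $U$ the restriction $Z\to Z|_U$ has fibres of equal size. The standard estimate for multinomial coefficients gives
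\[
2^{mH(\xi_U)-O(\log m)}\le\big|Z|_U\big|\le2^{mH(\xi_U)}.
\]

For each edge $e$, let $T_e$ contain each element of $Z|_e$ independently with probability $1/2$. Let $Z'$ be the set of elements of $Z$ in the join of the $T_e$. Then $\Ex|Z'|=\Omega(|Z|)$, so $|Z'|=\Omega(|Z|)$ with probability $\Omega(1)$. For $a=\lceil3m\alpha\rceil$, the probability that some $T_e$ is not $a$-thin is $O(2^{2am\alpha-a^2})=o(1)$. Fix an outcome in which $|Z'|=\Omega(|Z|)$ and all $T_e$ are $a$-thin.

Define $\B$ as follows. For each tuple $(v_1,\dots,v_j)\in R^\A$, with underlying edge $e$, and each $f\in T_e$, put $((v_1,f(v_1)),\dots,(v_j,f(v_j)))$ into $R^\B$. Then $\|\B\|=O(2^{m\alpha})$. The homomorphisms that send every $v$ to an element with first component $v$ correspond to the join of the $T_e$. A d-representation of $\Hom(\A,\B)$ can be restricted to these homomorphisms without increasing its size \cite[Lemma~5]{BV}. Call the restricted circuit $C$.

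Every tree decomposition has a bag $U$ with $H(\xi_U)\ge\beta$. So by Lemma~\ref{lem:thin}, each $h\in Z'$ has $h|_U\in L_U$ for a pair with $H(\xi_U)\ge\beta$. Each such pair accounts for at most $a^{|A|}|Z|\,2^{-m\beta+O(\log m)}$ elements of $Z$. Therefore $\|C\|\ge2^{m\beta-O(\log m)}$.

Given $N$, take the largest admissible $m$ for which the bound on $\|\B\|$ is at most $N$. Then $2^{m\alpha}=\Omega(N)$, and so $\mathsf d_\A(N)\ge N^{\entw(\A)-\delta}$ for all large $N$.
\end{proof}

\section{Conclusion}

For self-join-free queries, no data structure of almost linear size allows enumeration with constant delay and constant memory unless a deterministic d-representation of linear size already does. For acyclic queries this removes the hypothesis on matrix multiplication from the constant-memory dichotomy of Bagan, Durand and Grandjean. For d-representations of homomorphisms themselves, the optimal exponent is the entropic width.

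Three questions remain. First, some cyclic queries are weakly free-connex, for example the Boolean triangle query. For these a small structure exists, and whether it can be built in linear time is a question that our method does not address.

Second, our proof needs windows with a bounded number of probes, and so it needs small memory. Some restriction is unavoidable in the cell-probe model, as an enumerator with linear memory can read the whole database. It would be interesting to handle polylogarithmic memory.

Third, our bound for arbitrary data structures is $N^{1+\gamma}$, where $\gamma$ shrinks as the permitted delay and memory grow. We do not know whether such structures can ever be polynomially smaller than $N^{\entw(\A)}$ in the worst case. A negative answer would show that the exponent in Theorem~\ref{thm:entw} is optimal for every format.

\end{document}
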